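\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\al\alpha
\newcommand\be\beta
\newcommand\ga\gamma
\newcommand\de\delta
\newcommand\la\lambda
\newcommand\ka\kappa
\newcommand\si\sigma
\newcommand\Om\Omega
\newcommand\iy\infty
\newcommand\cA{\mathcal A}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\gm{\mathfrak m}
\newcommand\FF{\mathbb F}
\newcommand\QQ{\mathbb Q}
\newcommand\dup{\textup{d}}
\newcommand\const{\mathrm{const}\cdot}
\DeclareMathOperator\val{val}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Disc{Disc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\newenvironment{remark}{\begin{Remark}\rm}{\end{Remark}}
\newcommand\Proof{\noindent{\bf Proof}\quad}

\begin{document}
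\title{Linearization formulas as $p$-adic Selberg integrals:\\
the case of Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the linearization coefficients of Macdonald polynomials are
Selberg integrals over a non-archimedean local field. Here $t/q$ is the
order of the residue field and $q$ remains a free parameter. The result
holds for all weights and all reduced root systems. In rank one it
identifies Rogers' linearization formula for continuous $q$-ultraspherical
polynomials with the Selberg integral of Fu and Zhu. For the proof we write
the self-dual Macdonald function as an integral of a positive weight over
germs of plane curves. Self-duality then amounts to interchanging the two
coordinate axes. As a special case we obtain a product formula for a
$p$-adic Selberg integral of type $A_r$.
\end{abstract}

\section{Introduction}
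This paper gives an integral formula for the linearization coefficients of
Macdonald polynomials, also known as $(q,t)$-Littlewood--Richardson
coefficients. The integral is the Selberg integral associated with the root
system, taken over a $p$-adic field. Read in the other direction, the
formula evaluates these Selberg integrals for arbitrary exponents.

Our starting point is Koornwinder's paper \cite{Ko} on the dual addition
formula for continuous $q$-ultraspherical polynomials. His two proofs rest
on two properties of these polynomials, Rogers' \emph{linearization formula}
and \emph{self-duality}. We look for one structure which accounts for both
and which survives in several variables. With
$P_\ell:=\frac{(q;q)_\ell}{(t;q)_\ell}\,C_\ell(\,\cdot\,;t\,|\,q)$,
Rogers' formula begins as
\[
P_\ell P_m=P_{\ell+m}+
\frac{(1-t)(1-q^\ell)(1-q^m)(1-t^2q^{\ell+m-2})}
{(1-q)(1-tq^{\ell-1})(1-tq^{m-1})(1-tq^{\ell+m-1})}\,P_{\ell+m-2}+\cdots.
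\]
Let $p$ be a prime, $q=p^{-\tau}$ and $t=pq$. Then the displayed coefficient
is a $p$-adic beta integral:
\[
\frac{t-1}{1-q}\int_{\QQ_p}|x|^{-\ell\tau}\,|1-x|^{-m\tau}\,\dup x
\qquad(\ell\tau,\,m\tau<1<(\ell+m)\tau).
\]
Our main result, Theorem \ref{main}, extends this to all coefficients and to
the Macdonald polynomials $P_\la$ of any reduced root system. Let
$\al_1,\ldots,\al_r$ be the simple roots and $\ga=\sum_i\ga_i\al_i$. Then the
coefficient of $P_{\la+\mu-\ga}$ in $P_\la P_\mu$ equals
\begin{equation}
t^\ga\int\prod_{i=1}^r w(F_i;q_i)\,|F_i(0)|^{-\tau(\la,\al_i)}\,
|F_i(1)|^{-\tau(\mu,\al_i)}
\prod_{i<j}|\Res(F_i,F_j)|^{\tau(\al_i,\al_j)}\,\dup F_1\cdots\dup F_r.
\label{intro}
\end{equation}
Here $F_i$ runs over the monic polynomials of degree $\ga_i$, and $w$ is a
power of the absolute value of the discriminant times a local gamma factor,
see \eqref{w}. The integral is a rational function of the parameters, and
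outside its domain of convergence \eqref{intro} denotes this rational
function.

The proof uses a second result, Theorem \ref{curves}. It expresses the series
which interpolates the $P_\la$ as an integral over $r$-tuples of germs of
plane curves. The variable of the polynomial records the intersection
numbers with one coordinate axis, and the spectral variable records those
with the other axis. Thus self-duality is visible in the integrand.

A $p$-adic meaning of Macdonald polynomials is classical for $q=0$ and
$t=1/p$, where they are spherical functions and their linearization
coefficients are given by Hall polynomials \cite[Ch.~II, III, V]{M1}. For
type $A$ and two parameters there are geometric interpretations by
Braverman, Finkelberg \& Shiraishi \cite{BFS} and by Mellit \cite{Me}. For
the linearization coefficients in general Yip \cite{Y} gave a sum over alcove
walks. Real Selberg integrals associated with root systems were proposed by
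Mukhin \& Varchenko \cite{MV} in cases of multiplicity one, and families of
type $A$ were evaluated by Tarasov \& Varchenko \cite{TV} and Warnaar
\cite{W}. Fu \& Zhu \cite{FZ} evaluated the rank one integral over local
fields of characteristic zero, and the weight $w$ is theirs. We have not
found the connection with linearization coefficients in the literature, even
in rank one.

Two limitations should be stated. First, our parameters satisfy
$t_\al=pq_\al$. For types $A$, $D$, $E$ this loses nothing, since the
coefficients are rational in $q,t$ and are determined by these values. For
two root lengths we obtain a two-parameter subfamily of Macdonald's three
parameters. Second, the integrals are used in the range $0<q<1<t$. They
therefore do not settle the conjectured nonnegativity of the linearization
coefficients for $0<q,t<1$, which goes back to Stanley \cite{St} in the Jack
case.

Section \ref{rankone} compares the formulas of Rogers and of Fu \& Zhu.
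Section \ref{prelim} prepares the material on Macdonald polynomials. The two
integral representations are proved in Section \ref{new}. Special and limit
cases follow in Section \ref{special}.

\paragraph{Note}
We use the notation of \cite{GR} for $q$-shifted factorials. By $[y^\be]\,G$
we mean the coefficient of $y^\be$ in the whole expression $G$ which follows.
Quotients of infinite products are regarded as formal power series.

\section{The linearization formula in rank one}
\label{rankone}
Throughout, $K$ is a non-archimedean local field of any characteristic, with
ring of integers $\cO$, prime element $\varpi$, valuation $\val$ and residue
field $\FF_p$. Thus $p$ is a prime power and $|x|=p^{-\val x}$. On the monic
polynomials $F\in K[X]$ of given degree let $\dup F$ be the Haar measure in
the coefficients for which the $F\in\cO[X]$ have total mass 1.

Let $F$ be separable. For an irreducible factor $h$ of $F$ let $n_h$ be the
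residue degree and $D_h$ the discriminant of the field $K[X]/(h)$ over $K$.
Put
\begin{equation}
\begin{split}
\de(F)&:=\tfrac12\Big(\val\Disc F-\sum_h\val D_h\Big),\\
w(F;q)&:=(pq^2)^{\de(F)}\prod_h\frac{1-(pq)^{-n_h}}{1-q^{n_h}}\,.
\end{split}
\label{w}
\end{equation}
If $F\in\cO[X]$ then $p^{\de(F)}$ is the index of $\cO[X]/(F)$ in its
normalization. For $q=p^{-\tau}$ the weight $w(F;q)$ equals
$|\Disc F|^{\tau-\frac12}$ times the product of the gamma functions of the
fields $K[X]/(h)$ at $\tau$. For $K$ itself this gamma function is
$\Gamma_K(\tau)=(1-p^{\tau-1})/(1-p^{-\tau})$. The inseparable $F$ form a
null set and will be ignored.

For unramified characters, and up to normalization, the formula of
Fu \& Zhu \cite{FZ} reads
\begin{multline}
\int_{\deg F=n}w(F;p^{-\tau})\,|F(0)|^{A-1}|F(1)|^{B-1}\,\dup F\\
=\prod_{j=0}^{n-1}
\frac{\Gamma_K(A+j\tau)\,\Gamma_K(B+j\tau)\,\Gamma_K((j+1)\tau)}
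{\Gamma_K(A+B+(n+j-1)\tau)}\,.
\label{FZ}
\end{multline}
Rogers' formula \cite[(8.5.1)]{GR} can be written as
\begin{equation}
P_\ell P_m=\sum_{n=0}^{\min(\ell,m)}
\frac{(t,q^{\ell-n+1},q^{m-n+1},t^2q^{\ell+m-2n};q)_n}
{(q,tq^{\ell-n},tq^{m-n},tq^{\ell+m-2n+1};q)_n}\,P_{\ell+m-2n}.
\label{Rogers}
\end{equation}
Its coefficients are the normalized $q$-Racah weights on which \cite{Ko} is
based. Put $q=p^{-\tau}$, $t=pq$, $A=1-\ell\tau$ and $B=1-m\tau$. Comparison
factor by factor shows that the $n$th coefficient in \eqref{Rogers} is $t^n$
times \eqref{FZ}. Neither formula will be used in the proofs below.

\section{Macdonald polynomials and their Harish-Chandra series}
\label{prelim}
\subsection{Macdonald polynomials}
Let $R$ be a reduced irreducible root system of rank $r$ whose shortest roots
have squared length 2. We write $R_+$ for the positive roots,
$\al_1,\ldots,\al_r$ for the simple roots, $W$ for the Weyl group, $P$ for
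the weight lattice and $P_+$ for the dominant weights. Let $Q_+$ consist of
the $\be=\sum_i\be_i\al_i$ with integers $\be_i\ge0$. Put
$|\be|:=\sum_i\be_i$, and write $\be'\le\be$ if $\be-\be'\in Q_+$. The
parameters are
\[
q_\al:=q^{(\al,\al)/2},\qquad t_\al:=pq_\al,\qquad
q_i:=q_{\al_i},\qquad t_i:=t_{\al_i}.
\]
In this section $q$ and $p$ are indeterminates.

The letters $a,b,c,s,t,x,y,z$ will denote $r$-tuples, which are multiplied
componentwise, and $x^\be:=\prod_ix_i^{\be_i}$. In particular
$t=(t_1,\ldots,t_r)$. For a weight $\la$ we let $q^\la$ be the $r$-tuple with
entries $q^{(\la,\al_i)}$. We put $z_i:=e^{-\al_i}$.

Call $p$ \emph{integral} if $p=q^j$ with $j\in\{0,6,12,\ldots\}$. Then
$t_\al=q_\al^{k_\al}$ with positive integers $k_\al$, and $t=q^{\rho_k}$ with
$\rho_k:=\frac12\sum_{\al\in R_+}k_\al\al$. For integral $p$ the
\emph{Macdonald polynomials} \cite{M2}
\[
P_\la=e^\la\sum_{\be\in Q_+}A_\be(\la)\,z^\be\qquad(\la\in P_+,\ A_0(\la)=1)
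\]
are the $W$-invariant orthogonal polynomials for the weight
$\Delta:=\prod_{\al\in R}(e^\al;q_\al)_{k_\al}$. The $A_\be(\la)$ are the
values of rational functions of $q$ and $p$, and these define $P_\la$ for
general $p$. The \emph{linearization coefficients} are given by
\begin{equation}
P_\la P_\mu=\sum_{\nu\in P_+}C_{\la\mu}^\nu\,P_\nu,\qquad
C_{\la\mu}^\nu:=0\quad(\nu\in P\setminus P_+).
\label{lin}
\end{equation}

We need three results of Cherednik. Let $P_\la[\xi]$ be the value of $P_\la$
under $e^\nu\mapsto q^{(\nu,\xi)}$. For integral $p$ we have the evaluation
formula \cite{C2} and the Gaussian identity \cite[Theorem 1.2]{C3}:
\begin{gather}
P_\mu[\rho_k]=\const q^{-(\mu,\rho_k)}
\prod_{\al\in R_+}\big(q^{(\mu+\rho_k,\al)};q_\al\big)_{k_\al},
\label{eval}\\
\begin{split}
&\sum_{\nu\in P}q^{(\nu,\nu)/2}\,[e^\nu]\,P_\la P_\mu\Delta\\
&\qquad=\const q^{(\la,\la)/2+(\mu,\mu)/2+(\la+\mu,\rho_k)}\,
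P_\la[\mu+\rho_k]\,P_\mu[\rho_k].
\end{split}
\label{gauss}
\end{gather}
The constants are nonzero and independent of $\la,\mu$. (Our $R$ is the
$R^\vee$ of \cite{C3}, where antidominant weights are used as labels.)

Thirdly, for every $\pi\in P_+$ there is a $q$-difference operator $D_\pi$
which has the $P_\la$ as eigenfunctions \cite{C1}, see also \cite{M2,LS}.
Normalize it suitably and expand its coefficients in powers of $z$. Then
\begin{equation}
\begin{split}
D_\pi\big(e^\la z^{\be'}\big)&=q^{(\pi,\la)}e^\la
\sum_{\be\ge\be'}d^\pi_{\be\be'}(q^{-\la})\,z^\be,\qquad
D_\pi P_\la=q^{(\pi,\la)}d^\pi_{00}(q^{-\la})\,P_\la,\\
d^\pi_{\be\be}(s)&=\sum_{\nu\in W\pi}q^{-(\nu,\be)}(s/t)^{\pi-\nu},
\end{split}
\label{oper}
\end{equation}
where all $d^\pi_{\be\be'}(s)$ are polynomials in $s$ over
$\QQ[q^{\pm1},p^{\pm1}]$.

\subsection{The Harish-Chandra series}
The series introduced here is well known \cite{LS,NS,S}. We derive the
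properties needed in our normalization. Let
\[
\cR:=\QQ\big[q^{\pm1},\,p^{\pm1},\,(1-q^n)^{-1}\ (n\ge1)\big].
\]

\begin{lemma}
\label{HC}
For each $\be\in Q_+$ there is a rational function $g_\be(s)$ over $\QQ(q,p)$
which is regular at $s=q^{-\la}$ with value $A_\be(\la)$ for all
$\la\in P_+$. It is regular at $s=0$, with Taylor coefficients in $\cR$.
\end{lemma}
\Proof
Put $g_0:=1$ and use induction on $|\be|$. For any $\pi$ with
$d^\pi_{00}\ne d^\pi_{\be\be}$ consider
\begin{equation}
\big(d^\pi_{00}-d^\pi_{\be\be}\big)^{-1}
\sum_{\be'<\be}d^\pi_{\be\be'}\,g_{\be'}.
\label{grec}
\end{equation}
By \eqref{oper} this takes the value $A_\be(\la)$ at every point $q^{-\la}$
where $d^\pi_{00}-d^\pi_{\be\be}$ does not vanish. These points are Zariski
dense, so \eqref{grec} does not depend on $\pi$. Call it $g_\be$.

For each $\la$ there is a $\pi$ for which $q^{-\la}$ is such a point. Indeed,
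for integral $p=q^j$ with $j$ large, the vectors $\la+\rho_k$ and
$\la-\be+\rho_k$ are dominant and distinct, so some orbit sum
$\sum_{\nu\in W\pi}e^\nu$ separates them. Finally, for strictly dominant
$\pi$ the polynomial $d^\pi_{00}-d^\pi_{\be\be}$ has constant term
$1-q^{-(\pi,\be)}$, which is a unit in $\cR$.\qed

\medskip
The last step also shows that $g_\be$ can be specialized to any integral $p$.
It then still takes the value $A_\be(\la)$ at $q^{-\la}$ if all $(\la,\al_i)$
are large.

With $z=x/t$ define the following power series in $x$:
\begin{align}
U(x)&:=\prod_{\al\in R_+}
\frac{(p^{-1}z^\al;q_\al)_\iy}{(q_\al z^\al;q_\al)_\iy}\,,\qquad
V(x):=\prod_{\al\in R_+}
\frac{(z^\al,q_\al z^\al;q_\al)_\iy}{(t_\al z^\al,p^{-1}z^\al;q_\al)_\iy}\,,
\label{UV}\\
\Phi(x|s)&:=U(x)\sum_{\be\in Q_+}g_\be(s)\,z^\be
=\sum_\be\Phi_\be(s)\,x^\be
=\sum_{\be,\be'}\Phi_{\be,\be'}\,x^\be s^{\be'}.
\label{Phi}
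\end{align}
The coefficients $U_\be$, $V_\be$ and $\Phi_{\be,\be'}$ lie in $\cR$. By
Lemma \ref{HC},
\begin{equation}
\Phi(x|q^{-\la})=U(x)\,e^{-\la}P_\la\quad(x=tz),\qquad
\Phi(x|1)=U(x),\qquad\Phi(0|s)=1.
\label{PhiP}
\end{equation}
Taking logarithms in \eqref{UV} gives
\begin{equation}
\log U=\sum_{n\ge1}\frac{L_n}n\,,\quad
\log V=\sum_{n\ge1}(p^n-1)\,\frac{L_n}n\,,\quad
L_n:=\sum_{\al\in R_+}\frac{q_\al^n-p^{-n}}{1-q_\al^n}\,(x/t)^{n\al}.
\label{log}
\end{equation}
The factor $p^n-1$ is the number of nonzero elements of $\FF_{p^n}$. It is
through this factor that $t/q$ will become the order of a finite field.

\subsection{A recursion and an orthogonality relation}
For $m\in Q_+$ put
\[
\ka_m:=q^{(m,m)/2}\,t^{-m}.
\]
The next two propositions are power series versions of identities which
Chalykh \& Etingof \cite{CE} proved for Baker--Akhiezer functions.

\begin{proposition}
As formal power series in $x$ and $s$,
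\begin{equation}
\Phi(x|s)=\sum_{m\in Q_+}\ka_m\,(xs)^m\,[y^m]\,\Phi(y|x)\,\Phi(y|s)\,V(y).
\label{G}
\end{equation}
\end{proposition}
\Proof
All coefficients are Laurent polynomials in $p$, so we may assume that $p$ is
integral. We will extract \eqref{G} from \eqref{gauss} by comparing degrees
in $q$.

Under $q\mapsto q^{-1}$ the weight $\Delta$ changes only by a constant
factor, and at $q=0$ it is the Weyl density. So the Gram--Schmidt process
shows that $A_\be(\la)$ is regular at $q=0$ and at $q=\iy$. Hence
$\deg A_\be(\la)\le0$, and the coefficients of $P_\la P_\mu\Delta$ have
degrees bounded above independently of $\la$ and $\mu$.

For integral $p$ we have
\[
U=\prod_{\al\in R_+}(q_\al^{1-k_\al}z^\al;q_\al)_{k_\al},\qquad
UV=\prod_{\al\in R_+}(z^\al;q_\al)_{k_\al}.
\]
By reversing the order of the factors in $\Delta$ and in \eqref{eval} we get
\[
\Delta=\const e^{2\rho_k}\,(U^2V)(tz),\qquad
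P_\mu[\rho_k]=\const q^{(\mu,\rho_k)}\,U(q^{-\mu}).
\]
Now put $s=q^{-\la}$, $x=q^{-\mu}$ and $\eta:=\la+\mu+2\rho_k$. By
$W$-invariance \eqref{gauss} becomes
\begin{equation}
\sum_{\nu\in P_+}|W\nu|\,q^{((\nu,\nu)-(\eta,\eta))/2}\,
[e^\nu]\,P_\la P_\mu\Delta
=\const U(x)\sum_\be A_\be(\la)\,(x/t)^\be.
\label{gauss2}
\end{equation}
Suppose that all $(\la,\al_i)$ and $(\mu,\al_i)$ are at least $n$. On the left
only $\nu=\eta-m$ with $m\in Q_+$ occur, and then
\[
\tfrac12\big((\nu,\nu)-(\eta,\eta)\big)=\tfrac12(m,m)-(m,\eta)
=-\tfrac12(m,\eta+\nu)\le-n|m|.
\]
Fix $M$. If $|m|\le M$ and $n$ is large, then $\nu$ is strictly dominant, and
its term is a fixed constant times the $m$th term of \eqref{G}, regarded as a
rational function of $x,s$. The terms of \eqref{gauss2} with $|m|>M$ or
$|\be|>M$ have degree at most $-(M+1)n+O(1)$. Therefore, for a constant $C$
independent of $M$, the rational function
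\[
H(x,s):=C\sum_{|m|\le M}\ka_m(xs)^m\,[y^m]\big(\Phi(y|x)\Phi(y|s)V(y)\big)
-U(x)\sum_{|\be|\le M}g_\be(s)(x/t)^\be
\]
satisfies
\begin{equation}
\deg H(q^{-\mu},q^{-\la})\le-(M+1)n+O(1)\qquad(n\to\iy).
\label{degH}
\end{equation}

The function $H$ is regular at the origin. Give the $2r$ variables $x_i,s_i$
rational weights in $[1,2]$ such that the monomials of total degree at most
$M$ have distinct weights. Let $(\mu,\al_i)$ and $(\la,\al_i)$ be $n$ times
these weights, with $n$ sufficiently divisible. Suppose that the Taylor
series of $H$ contains a term of total degree at most $M/2$. Then it has a
unique term of least weight, and this weight $\omega$ is at most $M$. So the
left-hand side of \eqref{degH} equals $-\omega n+O(1)$, a contradiction.

Since $M$ is arbitrary, \eqref{G} holds with a factor $C$ on the right. The
constant terms give $C=1$.\qed

\medskip
We record two consequences. Since the right-hand side of \eqref{G} is
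symmetric, we have the \emph{self-duality}
\begin{equation}
\Phi(x|s)=\Phi(s|x).
\label{dual}
\end{equation}
Next, the coefficient of $x^\be$ in \eqref{G} is the finite identity
\[
\Phi_\be(s)=\sum_{0\le m\le\be}\ka_m s^m\sum_{m'+m''+m'''=m}
\Phi_{m',\be-m}\,\Phi_{m''}(s)\,V_{m'''}
\]
between rational functions of $s$. On the right $\Phi_\be(s)$ occurs only
once, with coefficient $\ka_\be s^\be$. By induction,
\begin{equation}
\Phi_\be(s)\in\cR\big[s,\ (1-\ka_ms^m)^{-1}\ (0<m\le\be)\big].
\label{den}
\end{equation}
At $s=q^{-\nu}$ and at $s=t^2q^\nu$ ($\nu\in P$) each of these denominators
has the form $1-p^{\mp|m|}q^j$ with $j$ an integer. So these substitutions
are allowed, and they remain allowed when $p$ is a fixed number greater
than~1.

\begin{proposition}
If $0\ne\be\in Q_+$ and $sc=t^2q^{-\be}$ then
\begin{equation}
[y^\be]\,\Phi(y|s)\,\Phi(y|c)\,V(y)=0.
\label{orth}
\end{equation}
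\end{proposition}
\Proof
Denote the left-hand side, a rational function of $s$, by $B$. For
$0\le m\le\be$ put
\[
T_m:=[x^my^{\be-m}]\,\Phi(x|y)\,\Phi(x|s)\,\Phi(y|c)\,V(x)\,V(y).
\]
Substitution of \eqref{G} for the first factor in \eqref{orth} gives
$B=\sum_m\ka_ms^m\,T_m$. Substitution for the second factor gives, by
\eqref{dual}, $B=\sum_m\ka_{\be-m}c^{\be-m}\,T_m$. From $sc=t^2q^{-\be}$ we
obtain
\[
\ka_{\be-m}c^{\be-m}=\ka_\be c^\be\cdot\ka_ms^m.
\]
Hence $B=\ka_\be c^\be B$, and so $B=0$.\qed

\section{The linearization formula as a Selberg integral}
\label{new}
In this section $p$ is a prime power. Whenever we integrate we assume that
\begin{equation}
0<q<1,\qquad t_i=pq_i>1\quad(i=1,\ldots,r).
\label{range}
\end{equation}
All integrands will then be nonnegative, so sums and integrals may be
interchanged freely.

\subsection{Germs of plane curves}
Let $\cA$ be a complete regular local ring of dimension two, with maximal
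ideal $\gm$ and residue field $\FF_p$. Examples are $\FF_p[[u,v]]$ and
$\cO[[X]]$. Let $\dup f$ be the Haar measure on $\cA$ for which the units
have total mass 1. The \emph{order} of $f\ne0$ is the largest $m$ with
$f\in\gm^m$. The \emph{intersection number} $(f\cdot g)$ of coprime elements
is the length of $\cA/(f,g)$.

For squarefree $f$ let $p^{\de(f)}$ be the index of $\cA/(f)$ in its
normalization. For an irreducible factor $h$ of $f$, also called a
\emph{branch}, let $n_h$ be the degree over $\FF_p$ of the residue field of
the normalization of $\cA/(h)$. Then the second formula in \eqref{w} defines
$w(f;q)$. It equals 1 if $f$ is a unit. For $f=(f_1,\ldots,f_r)\in\cA^r$ put
\begin{equation}
\Om(f):=\prod_{i=1}^r w(f_i;q_i)\prod_{i<j}q^{(\al_i,\al_j)(f_i\cdot f_j)}
\label{Om}
\end{equation}
if $f_1\cdots f_r$ is nonzero and squarefree, and $\Om(f):=0$ otherwise. For
$u\in\cA$ of order 1 write $(f\cdot u):=\sum_i(f_i\cdot u)\,\al_i\in Q_+$.
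This is defined outside the null set where $u$ divides some $f_i$.

Blow up the closed point of $\operatorname{Spec}\cA$. The exceptional curve
$E$ is a projective line over $\FF_p$. For a closed point $\xi\in E$ of
degree $d_\xi$ let $\cA_\xi$ be the completed local ring of the blown-up
surface, and let $e_\xi$ be a local equation of $E$. The ring $\cA_\xi$ is of
the same kind as $\cA$. On it we use the parameters $q^{d_\xi},p^{d_\xi}$,
which again satisfy \eqref{range}, and we denote the weight by $\Om_\xi$.

An element $f\in\cA$ of order $m$ has strict transforms $f_\xi:=f/e_\xi^m$.
Its initial form has the divisor $\sum_\xi(f_\xi\cdot e_\xi)\,\xi$ of degree
$m$ on $E$. It is squarefree if and only if all $f_\xi$ are. In that case its
branches correspond bijectively to those of the $f_\xi$, with the same
normalizations. We will use the classical formulas (see \cite[\S9.2]{L} for
blow-ups of regular surfaces)
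\begin{equation}
(f\cdot g)=\ord f\,\ord g+\sum_\xi d_\xi\,(f_\xi\cdot g_\xi),\qquad
\de(f)=\binom m2+\sum_\xi d_\xi\,\de(f_\xi).
\label{Noether}
\end{equation}
A squarefree element is resolved by finitely many blow-ups, and these depend
only on its class modulo some power of $\gm$. So $\Om$ is locally constant on
the open set where it is nonzero. In particular it is measurable.

Our integrands will depend only on the ideals $(f_i)$. The next lemma
characterizes the measure induced on these ideals.

\begin{lemma}
\label{lift}
Let $e\in\cA$ have order $1$, let $g\notin(e)$ and $j\ge1$. Call an ideal
$(g',e^{j+1})$ with $(g',e^j)=(g,e^j)$ a \emph{lifting} of $(g,e^j)$.
\begin{enumerate}
\item[\rm(a)] The map $h\mapsto(g+e^jh,e^{j+1})$ is a bijection from
$\cA/(g,e)$ onto the set of liftings.
\item[\rm(b)] On the set of ideals $(g)$ with $(g\cdot e)=n$, the image of
Haar measure is the unique measure of total mass $p^{-n}$ which, for every
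$j$, gives equal mass to all liftings of each $(g,e^j)$.
\end{enumerate}
\end{lemma}
\Proof
(a) If $(g',e^j)=(g,e^j)$ then $g'=\epsilon g+e^jh$, and reduction modulo $e$
shows that $\epsilon$ is a unit. So the map is onto. Suppose that
$g+e^jh'\equiv\epsilon(g+e^jh)$ modulo $e^{j+1}$. Then $e^j$ divides
$(1-\epsilon)g$, hence $1-\epsilon$, and so $h'-h\in(g,e)$. Conversely, if
$h'-h\equiv h''g$ modulo $e$, the congruence holds with the unit
$\epsilon=1+e^jh''$.

(b) The total mass is read off in the discrete valuation ring $\cA/(e)$. The
liftings have equal mass by (a) and translation invariance. The ideal $(g,e)$
depends only on $n$. For each $j$ the map $(g)\mapsto(g,e^j)$ is continuous
from a compact space to a finite set, and together these maps separate
points. This gives the uniqueness.\qed

\medskip
In the same way a product of such measures is characterized by its total mass
and by giving equal mass to all simultaneous liftings.

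\begin{lemma}
\label{blow}
Fix effective divisors on $E$ of degrees $m_1,\ldots,m_r$ and put
$m:=\sum_im_i\al_i$. Consider the $f\in\cA^r$ for which the initial form of
$f_i$ has the $i$th divisor. Under passage to the ideals generated by the
strict transforms, the measure $\Om(f)\,\dup f$ becomes
\[
\ka_m\prod_\xi\Om_\xi(f_\xi)\,\dup f_\xi,
\]
where $(f_\xi\cdot e_\xi)$ is prescribed by the multiplicities of the
divisors at $\xi$.
\end{lemma}
\Proof
First consider one element $f$ and one divisor $D=\sum_\xi n_\xi\,\xi$ of
degree $m$. The admissible $f$ fill $p-1$ cosets of $\gm^{m+1}$, and $\cA$ has
mass $p/(p-1)$. Their total mass is therefore
\[
p^{-m(m+3)/2}=p^{-m(m+1)/2}\prod_\xi p^{-d_\xi n_\xi}.
\]
The class of $f$ modulo $\gm^{m+j}$ determines all ideals $(f_\xi,e_\xi^j)$.
Adding $h\in\gm^{m+j}$ to $f$ adds $e_\xi^j\,(h/e_\xi^{m+j})$ to $f_\xi$. The
resulting additive map
\[
\gm^{m+j}\longrightarrow\bigoplus_\xi\cA_\xi/(f_\xi,e_\xi)
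\]
is the restriction of binary forms of degree $m+j$ to the subscheme $D$ of
$E$. It is onto because $m+j\ge\deg D-1$. Hence all simultaneous liftings have
equal mass. By Lemma \ref{lift}, $\dup f$ becomes
$p^{-m(m+1)/2}\prod_\xi\dup f_\xi$.

Apply this to each $f_i$. By \eqref{Noether} the quotient
$\Om(f)/\prod_\xi\Om_\xi(f_\xi)$ depends only on the $m_i$. The total factor is
\[
\prod_i p^{-m_i(m_i+1)/2}\,(pq_i^2)^{m_i(m_i-1)/2}
\prod_{i<j}q^{(\al_i,\al_j)m_im_j}
=q^{(m,m)/2}\prod_i(pq_i)^{-m_i},
\]
which equals $\ka_m$.\qed

\subsection{An integral representation of the Harish-Chandra series}
\begin{theorem}
\label{curves}
Assume \eqref{range} and let $u,v$ generate $\gm$. Then
\begin{align}
\int_{\cA^r}\Om(f)\,x^{(f\cdot u)}s^{(f\cdot v)}\,\dup f&=\Phi(x|s),
\label{Z2}\\
\int_{\cA^r}\Om(f)\,x^{(f\cdot u)}\,\dup f&=U(x).
\label{Z1}
\end{align}
These are identities of formal power series, in which every coefficient on
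the left is a convergent integral.
\end{theorem}
\Proof
Denote the left-hand sides by $Z(x|s)$ and $Z(x)$. A priori their
coefficients $Z_{\be,\be'}$ and $Z_\be$ lie in $[0,\iy]$. Let $0$ and $\iy$ be
the points where the strict transforms of $u$ and $v$ meet $E$. Write $Z^\xi$
for the corresponding integrals over $\cA_\xi$. There $e_\xi$ takes the role
of $u$, and for $\xi=0,\iy$ the strict transform of $u$, respectively $v$,
takes the role of $v$. Sum Lemma \ref{blow} over all divisors and use
\eqref{Noether}. This gives
\begin{align}
Z(x|s)&=\sum_m\ka_m(xs)^m\,[y^m]\,Z^0(y|x)\,Z^\iy(y|s)
\prod_{\xi\ne0,\iy}Z^\xi(y^{d_\xi}),
\label{B2}\\
Z(x)&=\sum_m\ka_mx^m\,[y^m]\,Z^0(y|x)\prod_{\xi\ne0}Z^\xi(y^{d_\xi}),
\label{B1}
\end{align}
where $y^d:=(y_1^d,\ldots,y_r^d)$.

The series $\Phi$ and $U$ satisfy the same equations. Indeed, the degrees
$d_\xi$ dividing $n$, for $\xi\ne0,\iy$, add up to $p^n-1$. Hence, by
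\eqref{log},
\begin{equation}
\prod_{\xi\ne0,\iy}U\big(y^{d_\xi};\,q^{d_\xi},p^{d_\xi}\big)=V(y).
\label{Euler}
\end{equation}
So the analogue of \eqref{B2} is \eqref{G}, and the analogue of \eqref{B1} is
its case $s=1$. It remains to show that the equations determine the
integrals. We prove by induction on $n$, for all $\cA,q,u$ at once, that
\begin{equation}
Z_\be=U_\be\qquad(|\be|<n).
\label{ind}
\end{equation}

Clearly $Z_0=1$. An element $f_i$ with $(f_i\cdot u)=1$ is a single branch
with $\de=0$ and residue degree 1, and such elements have total mass $1/p$.
Hence
\[
Z_{\al_i}=\frac{1-t_i^{-1}}{p\,(1-q_i)}=U_{\al_i}.
\]
This is \eqref{ind} for $n=2$.

Assume \eqref{ind} for some $n\ge2$. We first claim that
\begin{equation}
Z_{\be,\be'}=\Phi_{\be,\be'}\qquad\text{if }\min(|\be|,|\be'|)<n.
\label{ind2}
\end{equation}
If $\be$ or $\be'$ is zero then both sides equal $\de_{\be,\be'}$. Otherwise
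take the coefficient of $x^\be s^{\be'}$ in \eqref{B2}. Only $m\le\be,\be'$
contribute, so $|m|<n$. Apart from coefficients covered by \eqref{ind}, only
$Z^0_{m',\be-m}$ and $Z^\iy_{m',\be'-m}$ with $m'\le m$ occur. These have
smaller total degree, so \eqref{ind2} follows by induction on
$|\be|+|\be'|$.

Now let $|\be|=n$ and take the coefficient of $x^\be$ in \eqref{B1}. By
\eqref{ind} and \eqref{ind2} all terms are known, except those in which
$m=\be$ and the whole of $m$ comes from a single point $\xi\ne0$ of degree 1.
There are $p$ such points. Thus
\begin{equation}
Z_\be=\ka_\be\sum_{\xi\ne0,\ d_\xi=1}Z^\xi_\be+B,\qquad
U_\be=p\ka_\be\,U_\be+B,
\label{contr}
\end{equation}
with the same finite $B\ge0$, which depends only on $q,p,\be$.

We have $p\ka_\be<1$. To see this, let $\al_i$ be a shortest simple root with
$\be_i>0$. Then $(\be,\be)$ is a positive integer multiple of
$(\al_i,\al_i)$, and so $p\ka_\be\le t_i\,t^{-\be}<1$ by \eqref{range}.

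For fixed $q,p$ let $M_N$ be the supremum over all $\cA,u$ of the part of the
integral $Z_\be$ where $\de(f_1\cdots f_r)\le N$. In the terms displayed in
\eqref{contr} the product $f_1\cdots f_r$ has order $|\be|\ge2$, so the
blow-up lowers its $\de$ by at least 1. Hence $M_N\le p\ka_\be M_{N-1}+B$,
with $M_{-1}=0$. By monotone convergence,
\[
Z_\be\le B/(1-p\ka_\be)=U_\be.
\]
The infimum $I$ of $Z_\be$ over all $\cA,u$ is therefore finite. By
\eqref{contr} it satisfies $I\ge p\ka_\be I+B$, that is, $I\ge U_\be$. This
completes the induction. Together \eqref{ind} and \eqref{ind2} prove the
theorem.\qed

\begin{remark}
In \eqref{Z2} the self-duality \eqref{dual} is the interchange of $u$ and $v$,
and Cherednik's Gaussian identity is the change of variables under a blow-up.
The idea of deriving a functional equation for an integral over plane curves
by blowing up occurs in Gorsky \cite{Go}, who treats a motivic integral of
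the Milnor number over parametrized branches.
\end{remark}

\subsection{The Selberg integral}
Let $F=(F_1,\ldots,F_r)$ be a tuple of monic polynomials over $K$. Write
$\deg F:=\sum_i(\deg F_i)\,\al_i$ and
$\val F(\zeta):=\sum_i(\val F_i(\zeta))\,\al_i$, and put
\[
\Om(F):=\prod_{i=1}^r w(F_i;q_i)
\prod_{i<j}q^{(\al_i,\al_j)\val\Res(F_i,F_j)}.
\]
For $\ga\in Q_+$ and tuples $a,b$ of positive numbers define the
\emph{Selberg integral}
\begin{equation}
S_\ga(a,b):=\int_{\deg F=\ga}\Om(F)\,a^{\val F(0)}\,b^{\val F(1)}\,\dup F.
\label{S}
\end{equation}
For $q=p^{-\tau}$, $a=q^{-\la}$ and $b=q^{-\mu}$ this is the integral in
\eqref{intro}.

\begin{theorem}
\label{selberg}
Assume \eqref{range} and define $c$ by $abc=t^2q^{-\ga}$. Suppose that
\begin{equation}
\ka_ma^m<1,\qquad\ka_mb^m<1,\qquad\ka_mc^m<1\qquad(0<m\le\ga).
\label{conv}
\end{equation}
Then the integral \eqref{S} converges, and
\begin{equation}
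S_\ga(a,b)=[y^\ga]\,\Phi(y|a)\,\Phi(y|b)\,\Phi(y|c)\,\frac{V(y)}{U(y)}\,.
\label{Sval}
\end{equation}
\end{theorem}
\Proof
First we integrate over polynomials with coefficients in $\cO$. For a closed
point $\xi$ of the affine line over $\FF_p$ let $\cA_\xi$ now be the completed
local ring of $\cO[X]$ at $\xi$.

Consider the monic $F\in\cO[X]$ with a given reduction $\overline F$. They
have total mass
$p^{-\deg F}=\prod_\xi p^{-d_\xi(F\cdot\varpi)_\xi}$. Their measure is
invariant under $F\mapsto F+\varpi^jh$ with $\deg h<\deg F$, and the classes
of these $h$ fill
\[
\FF_p[X]/(\overline F)=\bigoplus_\xi\cA_\xi/(F,\varpi).
\]
By Lemma \ref{lift} with $e=\varpi$, the measure $\dup F$ becomes the product
of the Haar measures of the $\cA_\xi$ on passage to the ideals generated by
$F$.

Furthermore $\cO[X]/(F)=\prod_\xi\cA_\xi/(F)$, and $\val\Res(F,F')$ is the
length of the $\cO$-module $\cO[X]/(F,F')$. Hence
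$\Om(F)=\prod_\xi\Om_\xi(F)$ for tuples. Also, $\val F(0)$ is the intersection
number with $X$ at $\xi=0$, and $\val F(1)$ is that with $X-1$ at $\xi=1$.
Theorem \ref{curves} and \eqref{Euler} now give
\begin{align}
\sum_\be y^\be\int_{\substack{\deg F=\be\\F_i\in\cO[X]}}
\Om(F)\,a^{\val F(0)}b^{\val F(1)}\,\dup F
&=\Phi(y|a)\,\Phi(y|b)\,\frac{V(y)}{U(y)}\,,
\label{inner}\\
\sum_\be y^\be\int_{G_i\equiv X^{\be_i}\bmod\varpi}
\Om(G)\,c^{\val G(0)}\,\dup G&=\Phi(y|c).
\label{outer}
\end{align}
At first these are identities of formal power series. By \eqref{den} and
\eqref{conv}, the coefficients of $y^\be$ with $\be\le\ga$ converge at the
given $a,b,c$.

A general monic $F_i$ factors uniquely as $F_i'F_i''$ with monic factors,
where the roots of $F_i'$ have absolute value at most 1 and those of $F_i''$
have absolute value greater than 1. Let $n_i:=\deg F_i''$ and
\[
G_i(X):=X^{n_i}F_i''(1/X)/F_i''(0),\qquad
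\si_i:=\val G_i(0)=-\val F_i''(0).
\]
Then $F_i'$ and $G_i$ run over the domains of \eqref{inner} and
\eqref{outer}. The Jacobian of multiplication has absolute value
$|\Res(F_i',F_i'')|=p^{(\ga_i-n_i)\si_i}$, and
$\dup F_i''=p^{(n_i+1)\si_i}\,\dup G_i$. Hence
\[
\dup F_i=p^{(\ga_i+1)\si_i}\,\dup F_i'\,\dup G_i.
\]
For roots $\zeta,\zeta'$ we have $|\zeta-\zeta'|=|\zeta|$ if
$|\zeta|>1\ge|\zeta'|$, and
$|\zeta-\zeta'|=|\zeta\zeta'|\,|1/\zeta-1/\zeta'|$ if both exceed 1 in
absolute value. Therefore
\begin{gather*}
\de(F_i)=\de(F_i')+\de(G_i)-(\ga_i-1)\si_i,\\
\val\Res(F_i,F_j)=\val\Res(F_i',F_j')+\val\Res(G_i,G_j)
-\ga_j\si_i-\ga_i\si_j,\\
\val F_i(0)=\val F_i'(0)-\si_i,\qquad
\val F_i(1)=\val F_i'(1)-\si_i.
\end{gather*}
The irreducible factors of $F_i''$ and of $G_i$ define the same fields. So the
integrand of \eqref{S} becomes the integrand of \eqref{inner} at $F'$, times
$\Om(G)$, times the product over $i$ of the $\si_i$th powers of
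\[
\frac{p^{\ga_i+1}\,(pq_i^2)^{1-\ga_i}}{a_ib_i}
\prod_{j\ne i}q^{-(\al_i,\al_j)\ga_j}
=\frac{t_i^2\,q^{-(\ga,\al_i)}}{a_ib_i}=c_i.
\]
Thus $S_\ga(a,b)$ is the coefficient of $y^\ga$ in the product of
\eqref{inner} and \eqref{outer}.\qed

\medskip
Condition \eqref{conv} holds whenever $a_i,b_i,c_i\le t_i$ for all $i$. For $q$
close to 1 we have $q^{-(\ga,\al_i)}<t_i$, and then these inequalities hold on
a non-empty open set of $a,b$. So the integral determines a rational function
of $q,a,b$, which we again denote by $S_\ga(a,b)$. It depends on $K$ only
through $p$. By the observation following \eqref{den} we may substitute
$a=q^{-\la}$ and $b=q^{-\mu}$ in it.

\begin{theorem}[Linearization formula]
\label{main}
Let $R$ be a reduced irreducible root system and $K$ a non-archimedean local
field with residue field of order $p$. For all $\la,\mu\in P_+$ the Macdonald
polynomials with parameters $q_\al$ and $t_\al=pq_\al$ satisfy
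\begin{equation}
P_\la P_\mu=\sum_{\substack{\ga\in Q_+\\\la+\mu-\ga\in P_+}}
t^\ga\,S_\ga(q^{-\la},q^{-\mu})\,P_{\la+\mu-\ga},
\label{final}
\end{equation}
identically in $q$. If $\la+\mu-\ga$ is not dominant then
$S_\ga(q^{-\la},q^{-\mu})=0$.
\end{theorem}
\Proof
By \eqref{PhiP}, formula \eqref{lin} says that
\[
\frac{\Phi(y|q^{-\la})\,\Phi(y|q^{-\mu})}{U(y)}
=\sum_{\ga'\in Q_+}C_{\la\mu}^{\la+\mu-\ga'}\,(y/t)^{\ga'}\,
\Phi\big(y\big|q^{\ga'-\la-\mu}\big).
\]
Fix $\ga$ and put $c:=t^2q^{\la+\mu-\ga}$. Multiply both sides by
$\Phi(y|c)V(y)$ and take the coefficient of $y^\ga$. On the left we obtain
$S_\ga(q^{-\la},q^{-\mu})$, by \eqref{Sval}. On the right only $\ga'\le\ga$
contribute. Since $q^{\ga'-\la-\mu}c=t^2q^{-(\ga-\ga')}$, the terms with
$\ga'\ne\ga$ vanish by \eqref{orth}. What remains is
$t^{-\ga}C_{\la\mu}^{\la+\mu-\ga}$.\qed

\begin{remark}
No continuation is needed for the coefficient of $P_\nu$ in \eqref{final} if
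\eqref{range} holds and
\[
q^{-(\la,\al_i)},\ q^{-(\mu,\al_i)}\ \le\ t_i\ \le\ q^{-(\nu,\al_i)}
\qquad(i=1,\ldots,r).
\]
Then $C_{\la\mu}^\nu$ is a convergent integral of a positive function.
Similarly, \eqref{outer} and \eqref{PhiP} give a formula for the polynomials
themselves:
\[
U(tz)\,P_\la=\sum_{\be\in Q_+}t^\be\,e^{\la-\be}
\int_{G_i\equiv X^{\be_i}\bmod\varpi}\Om(G)
\prod_i|G_i(0)|^{-\tau(\la,\al_i)}\,\dup G\qquad(q=p^{-\tau}).
\]
Here all integrals converge if $q^{-(\la,\al_i)}\le t_i$. For given $q$ and
$\la$ this holds for all large $p$.
\end{remark}

\section{Special and limit cases}
\label{special}
By Theorem \ref{main} every product formula for linearization coefficients
evaluates a Selberg integral. For $R=A_1$, Rogers' formula \eqref{Rogers}
yields \eqref{FZ}, now also in positive characteristic.

For $R=A_r$ we obtain a $p$-adic counterpart of the integrals in \cite{TV,W}.
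Write $t$ for the number $pq$ and take $b=(b_1,1,\ldots,1)$. Let $c$ be as in
Theorem \ref{selberg}, and put
\[
n_j:=\ga_j-\ga_{j+1}\quad(\ga_{r+1}:=0),\qquad
u_{ij}:=\prod_{l=i}^j\frac t{a_l}\,,\qquad
v_{ij}:=\prod_{l=i}^j\frac{c_l}t\,.
\]

\begin{theorem}
For $R=A_r$ and $b=(b_1,1,\ldots,1)$ the rational function $S_\ga(a,b)$
vanishes unless $\ga_1\ge\cdots\ge\ga_r$. In that case
\begin{multline}
S_\ga(a,b)=t^{-|\ga|}\,
\frac{(q^{1-\ga_1}/b_1;q)_{\ga_1}}{(tq^{-\ga_1}/b_1;q)_{\ga_1}}
\prod_{j=1}^r\frac{(t;q)_{n_j}}{(q;q)_{n_j}}\\
\times\prod_{1\le i\le j\le r}
\frac{(q^{1-n_j}u_{ij}/t,\ t\,v_{ij};q)_{n_j}}
{(q^{-n_j}u_{ij},\ q\,v_{ij};q)_{n_j}}\,.
\label{Ar}
\end{multline}
\end{theorem}
\Proof
By Zariski density we may take $a=q^{-\la}$ and $b_1=q^{-m}$, with $m$ and all
$(\la,\al_i)$ large. Use partitions with $r+1$ parts. Then $\mu=(m)$, and
$\nu=\la+\mu-\ga$ has parts $\la_i+\eta_i$, where $\eta_1=m-\ga_1$ and
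$\eta_{j+1}=n_j$.

By Macdonald's Pieri formula \cite[Ch.~VI, (6.24) and \S6, Example 2]{M1},
$C_{\la\mu}^\nu$ vanishes if some $\eta_i$ is negative. Otherwise it equals
\[
\frac{(q;q)_m}{(t;q)_m}
\prod_{i=1}^{r+1}\frac{(t;q)_{\eta_i}}{(q;q)_{\eta_i}}
\prod_{1\le i<j\le r+1}
\frac{(q^{\la_i-\nu_j+1}t^{j-i-1},\ q^{\nu_i-\nu_j}t^{j-i+1};q)_{\eta_j}}
{(q^{\la_i-\nu_j}t^{j-i},\ q^{\nu_i-\nu_j+1}t^{j-i};q)_{\eta_j}}\,.
\]
Here $q^{\la_i-\la_j}t^{j-i}=u_{i,j-1}$ and
$q^{\nu_i-\nu_j}t^{j-i}=v_{i,j-1}$. Now \eqref{Ar} follows from
\eqref{final}.\qed

\medskip
Finally, by \eqref{Sval} the coefficient $t^\ga S_\ga(q^{-\la},q^{-\mu})$ is a
single rational function of $q$ and $p$, valid for all local fields. At the
formal value $p=1$ the $P_\la$ are Weyl characters, so this function becomes
the multiplicity of the highest weight $\la+\mu-\ga$ in the tensor product of
the irreducible representations with highest weights $\la$ and $\mu$. For $R$
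of type $A$, $D$ or $E$ we may also fix $t>1$, put $q=t/p$ and let $p\to\iy$.
Then it tends to the linearization coefficient of the Hall--Littlewood
polynomials with parameter $t$.

\end{document}
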